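\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Finitely smooth embeddings of smooth CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a negative answer to the regularity problem for CR embeddings.
In every positive CR dimension and codimension,
we construct a smooth CR manifold that has local embeddings of class $C^{k}$ for all finite $k$,
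although its smooth CR germs at one point are constant.
If the CR dimension and codimension are at least two,
smooth embeddability can fail in this way even at a strictly pseudoconvex point.
We also find a smooth CR structure on the three-sphere
that embeds globally in class $C^{k}$ for every $k$
and is not smoothly locally embeddable.
Finally, we show that the Szeg\H{o} projection
of a closed strictly pseudoconvex CR three-manifold
need not preserve smooth functions.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{local embedding problem} asks whether an abstract CR structure
comes from a submanifold of a complex Euclidean space.
Smooth strictly pseudoconvex structures of hypersurface type
have smooth local embeddings in dimension at least seven~\cite{Kur82,Aka87,Web89,GW12}.
Counterexamples in other cases go back to Nirenberg~\cite{Nir74};
see also \cite{JT82,Ros89,HN13,Cur26}.
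Their obstructions exclude embeddings of class $C^{1}$ as well as smooth ones.

This leaves the question of regularity,
which Hill and Nacinovich~\cite[Section 2]{HN13} describe as an open problem in general.
Under suitable pseudoconcavity assumptions,
all CR functions are smooth~\cite{AHNP10},
and hence so are all CR embeddings.
Without such assumptions a particular embedding can be irregular,
as happens already on the standard sphere.
The question is then one of existence:
\emph{if a smooth CR manifold has an embedding of class $C^{k}$,
does it have a smooth one, at least locally?}
Our first result says that it need not, even when $k$ can be taken arbitrarily large.
The \emph{type} $(n, d)$ of a CR manifold records its CR dimension $n$ and its CR codimension $d$.

\begin{theorem}
\label{thm:local}
Let $n, d \geq 1$.
\begin{enumerate}
\item There exist a smooth CR manifold $M$ of type $(n, d)$ and $p \in M$ as follows.
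For each finite $k$,
some neighborhood of $p$ has a $C^{k}$ CR embedding into $\bbC^{n + d}$;
but every smooth CR function defined near $p$ is constant near $p$.
\item For each integer $k \geq 2$,
there exist a smooth CR manifold $M$ of type $(n, d)$ and $p \in M$
such that $M$ has a $C^{k}$ CR embedding into $\bbC^{n + d}$,
while $d f(p) = 0$ for every $C^{k + 1}$ CR function $f$ near $p$.
\end{enumerate}
\end{theorem}

We deduce this from a general perturbation result (Theorem~\ref{thm:perturbation}).
For $d = 1$,
our examples agree to infinite order at $p$ with the hypersurface
\[
\Im w = (\Im z_{1})^{3} + (\Im z_{2})^{2} + \dots + (\Im z_{n})^{2}.
\]
In particular they are of finite type,
and the Levi form at $p$ has only one zero eigenvalue.
By the results recalled above,
this zero eigenvalue cannot be removed when $n \geq 3$.
In higher codimension,
even a positive definite Levi form does not help.

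\begin{theorem}
\label{thm:higher-codimension}
Let $n, d \geq 2$.
There exist a smooth CR manifold of type $(n, d)$ and a strictly pseudoconvex point of it
near which there is a $C^{k}$ CR embedding into $\bbC^{n + d}$ for every finite $k$,
but no smooth CR immersion.
\end{theorem}

In these theorems the domain of the embedding shrinks as $k$ grows.
One might hope to recover a smooth embedding by a Mittag-Leffler argument
when the domain is fixed.
This is also impossible.

\begin{theorem}
\label{thm:fixed-domain}
There exists a smooth CR structure on $S^{3}$
that has a global $C^{k}$ CR embedding into $\bbC^{4}$ for every finite $k$,
and has no smooth CR immersion on any neighborhood of a certain point.
\end{theorem}

The closest earlier phenomenon known to us concerns closed Levi-flat manifolds.
Ohsawa and Sibony~\cite{OS00} obtained projective embeddings of any finite regularity
from powers of a positive CR line bundle,
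and Adachi~\cite{Ada14} showed that smooth sections of these powers may not suffice.
That obstruction is global and involves the given line bundle;
Levi-flat manifolds always have smooth local embeddings.

Our last result is about a closed strictly pseudoconvex CR manifold of dimension three.
Its \emph{Szeg\H{o} projection} $\Pi$ is the orthogonal projection onto the space of $L^{2}$ CR functions.
In the smoothly embeddable case,
$\Pi$ preserves smooth functions~\cite{BS76,Koh86}.
Without embeddability,
the same holds for the spectral projections of the Kohn Laplacian
associated with $[0, \lambda]$, $\lambda > 0$, by Hsiao and Marinescu~\cite{HM17}.
On the non-embeddable Rossi sphere,
$\Pi$ is not pseudolocal~\cite{Bur79},
but it still preserves smooth functions because it commutes with $SU(2)$.
We show that this last property is lost after a small perturbation.

\begin{theorem}
\label{thm:Szego}
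Let $k$ be a positive integer.
Arbitrarily $C^{\infty}$-close to the standard CR structure on $S^{3}$,
there exists a smooth strictly pseudoconvex CR structure
that has a $C^{k}$ CR immersion into $\bbC^{3}$
and no non-constant smooth CR function.
For any smooth volume form,
its Szeg\H{o} projection has infinite rank
and does not map $C^{\infty}(S^{3})$ into itself.
\end{theorem}

The examples come from one observation.
If we compose an embedding with a holomorphic map that is singular at a boundary point,
the embedding loses regularity but the CR structure does not change.
A cut-off version of this composition therefore defines a \emph{smooth} CR structure.
We place the singularity at a point across which all CR functions are forced to extend holomorphically,
and then no other choice of CR functions can remove it.
The scheme of letting small perturbations accumulate at a point is Nirenberg's~\cite{Nir74}.
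Forced holomorphic extension was used by Barrett~\cite{Bar84}
to produce an irregular Bergman projection on a non-pseudoconvex domain.

Section~\ref{section:CR} fixes the terminology and lists the classical results that we use.
Section~\ref{section:perturbation} introduces the singular perturbations.
They are applied in Section~\ref{section:local}
to prove Theorems~\ref{thm:local} and \ref{thm:higher-codimension}.
A variant with singularities along annuli gives Theorem~\ref{thm:fixed-domain} in Section~\ref{section:fixed-domain}.
Section~\ref{section:Rossi} treats the Rossi sphere and proves Theorem~\ref{thm:Szego},
and Section~\ref{section:remarks} records two cases that we do not settle.

\section{CR manifolds}
\label{section:CR}

Throughout the paper, \emph{smooth} means $C^{\infty}$.
A \emph{CR structure of type $(n, d)$} on a smooth manifold $M$ of dimension $2 n + d$
is a smooth involutive subbundle $T^{0, 1} M \subset T M \otimes \bbC$ of rank $n$
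that contains no non-zero real vector.
We write $T^{1, 0} M$ for its conjugate.
A $C^{1}$ function is \emph{CR} if $T^{0, 1} M$ annihilates it.

For a $C^{1}$ map $F \colon M \to \bbC^{m}$,
we denote by $\Ker d F$ the kernel of the complex linear extension of $d F$ to $T M \otimes \bbC$.
We call $F$ a \emph{CR immersion} if $\Ker d F = T^{0, 1} M$,
and a \emph{CR embedding} if it is also a homeomorphism onto its image.

Set $N = n + d$.
A submanifold $M \subset \bbC^{N}$ of dimension $2 n + d$, with inclusion $\iota$,
is \emph{generic} if $T_{x} M + \ii\, T_{x} M = \bbC^{N}$ for all $x \in M$.
In this case $\Ker d \iota$ is a CR structure of type $(n, d)$.
Being a generic embedding is stable under $C^{1}$-small perturbations supported in a fixed compact set.
The same notions apply to submanifolds of a complex manifold.

A point $q \in M$ is \emph{strictly pseudoconvex}
if there is a real one-form $\theta$ annihilating $T^{1, 0} M$ such that
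\[
- \ii\, d \theta(L, \overline{L}) > 0
\qquad \text{for all } 0 \neq L \in T^{1, 0}_{q} M.
\]
We recall the standard peak function at such a point.

\begin{lemma}
\label{lem:peak}
Let $q$ be a strictly pseudoconvex point of a smooth generic submanifold $M \subset \bbC^{N}$.
There is a holomorphic polynomial $\ell$ with $\ell(q) = 0$ and $d \ell(q) \neq 0$
such that $\Re \ell > 0$ on a punctured neighborhood of $q$ in $M$.
\end{lemma}

\begin{proof}
Let $\rho_{1}, \dots, \rho_{d}$ be local defining functions of $M$.
By assumption,
some real linear combination $\rho$ of them
has positive definite complex Hessian on $T^{1, 0}_{q} M$.
After adding a large multiple of $\sum \rho_{j}^{2}$,
we may assume that $\rho$ is strictly plurisubharmonic at $q$.
Write its Taylor expansion as
\[
\rho(x) = - \Re \ell(x)
+ \sum \rho_{\mu \overline{\nu}}(q) (x_{\mu} - q_{\mu}) \overline{(x_{\nu} - q_{\nu})}
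+ O(|x - q|^{3})
\]
with a holomorphic polynomial $\ell$ vanishing at $q$.
Since $\rho = 0$ on $M$ and $d \rho(q) \neq 0$,
this $\ell$ has the required properties.
\end{proof}

We need two classical theorems in finite regularity.

\begin{theorem}[Baouendi--Treves~\cite{BT81}; see {\cite[Chapter 13, Theorem 1]{Bog91}}]
\label{thm:approximation}
Let $M \subset \bbC^{N}$ be a generic submanifold of class $C^{2}$,
and let $f$ be a $C^{1}$ CR function near $p \in M$.
On some neighborhood of $p$ in $M$,
the function $f$ is a uniform limit of holomorphic polynomials.
\end{theorem}

\begin{theorem}[Lewy, Levi; see {\cite[Section 2.6]{Hor90}}]
\label{thm:extension}
Let $M$ be a strictly pseudoconvex hypersurface of class $C^{4}$ in a complex surface.
Locally, every $C^{4}$ CR function on $M$ has an extension to the pseudoconvex side
that is holomorphic there and continuous up to $M$.
Moreover,
a holomorphic function on the pseudoconcave side extends holomorphically across $M$.
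\end{theorem}

\section{Singular perturbations of an embedding}
\label{section:perturbation}

Let $M \subset \bbC^{N}$ be a smooth generic submanifold,
$q \in M$ a strictly pseudoconvex point,
and $\ell$ as in Lemma~\ref{lem:peak}.
Take a relatively compact neighborhood $B$ of $q$ in $M$
with $\Re \ell > 0$ on $\overline{B} \setminus \{q\}$,
and $\chi \in C^{\infty}_{c}(B)$ equal to $1$ on an open neighborhood $B_{0}$ of $q$.
For an integer $k \geq 2$ and $\varepsilon > 0$, set
\begin{equation}
\label{eq:twist}
F_{\varepsilon} = \iota + \varepsilon \chi \cdot (\ell^{a_{1}}, \dots, \ell^{a_{N}}),
\qquad
a_{\nu} = k + \frac{\nu}{N + 1},
\end{equation}
where we use the principal branch.
We call $F_{\varepsilon}$ a \emph{twist of order $k$ at $q$}.
Since the construction is supported near $q$,
it also makes sense in a chart of a complex manifold.

The function $\zeta^{a}$ is of class $C^{k}$ on the closed right half-plane when $a > k$.
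Hence $F_{\varepsilon}$ is of class $C^{k}$,
and $F_{\varepsilon} \to \iota$ in $C^{k}$ as $\varepsilon \to 0$.
It is smooth away from $q$ and fixes $q$.

\begin{lemma}
\label{lem:smooth-structure}
For small $\varepsilon$,
the bundle $\Ker d F_{\varepsilon}$ is a smooth CR structure.
It equals $T^{0, 1} M$ on $B_{0}$ and outside $\supp \chi$,
and it converges to $T^{0, 1} M$ in $C^{\infty}$ as $\varepsilon \to 0$.
\end{lemma}

\begin{proof}
On $B_{0}$ we have
\[
d F_{\varepsilon} = (I + \varepsilon W)\, d \iota,
\qquad
W_{\nu \mu} = a_{\nu} \ell^{a_{\nu} - 1} \frac{\del \ell}{\del x_{\mu}}.
\]
The matrix $W$ is bounded,
so $\Ker d F_{\varepsilon} = \Ker d \iota$ there for small $\varepsilon$.
On $M \setminus \{q\}$,
the map $F_{\varepsilon}$ is a smooth generic embedding,
and it converges to $\iota$ in $C^{\infty}$ on compact subsets.
These two open sets cover $M$.
\end{proof}

The next proposition says that the singularity of $F_{\varepsilon}$
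survives composition with any non-constant holomorphic function.

\begin{proposition}
\label{prop:singularity}
Let $h$ be a non-constant holomorphic function on a connected neighborhood of $q$ in $\bbC^{N}$,
and let $m \geq 0$ be the order of vanishing of $d h$ at $q$.
Then $h \circ F_{\varepsilon}$ is not of class $C^{k + m + 1}$ on any neighborhood of $q$ in $M$.
\end{proposition}

\begin{proof}
Let $\mu$ be the smallest index such that $\del_{\mu} h$ vanishes at $q$ to order exactly $m$,
and let $P$ be the homogeneous part of degree $m$ of its Taylor series.
A non-zero holomorphic polynomial does not vanish identically on a generic real subspace.
Thus we can choose $v \in T_{q} M$ with $P(v)\, d \ell(v) \neq 0$.
Take a smooth curve $\gamma$ in $M$ with $\gamma(0) = q$ and $\gamma'(0) = v$.
As $\tau \downarrow 0$,
\[
\ell(\gamma(\tau))^{a_{\nu}} = \tau^{a_{\nu}} \bigl( d \ell(v)^{a_{\nu}} + O(\tau) \bigr).
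\]
The second derivatives of $h$ are $O(|x - q|^{\max(m - 1, 0)})$,
so Taylor's formula gives
\begin{equation}
\label{eq:Taylor}
h(F_{\varepsilon}(\gamma(\tau))) - h(\gamma(\tau))
= \varepsilon \sum_{\nu = 1}^{N} \ell(\gamma(\tau))^{a_{\nu}} (\del_{\nu} h)(\gamma(\tau))
+ O(\tau^{2 a_{1} + m - 1}).
\end{equation}
The terms with $\nu < \mu$ are $O(\tau^{a_{\nu} + m + 1})$,
and those with $\nu > \mu$ are $O(\tau^{a_{\nu} + m})$.
Moreover $2 a_{1} - 1 > k + 1 > a_{\mu}$.
Therefore \eqref{eq:Taylor} is equal to
\[
\varepsilon\, d \ell(v)^{a_{\mu}} P(v)\, \tau^{a_{\mu} + m} + o(\tau^{a_{\mu} + m}).
\]
The exponent lies strictly between $k + m$ and $k + m + 1$,
so this is not the behavior of a $C^{k + m + 1}$ function of $\tau$.
Since $h \circ \gamma$ is smooth, the assertion follows.
\end{proof}

We will superpose infinitely many perturbations.

\begin{lemma}
\label{lem:summation}
Let $p \in M$,
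and let $B_{j} \subset M$ be open sets whose closures are compact, pairwise disjoint,
do not contain $p$, and converge to $p$.
Let $2 \leq k_{1} \leq k_{2} \leq \cdots$.
Suppose that $R_{j, \varepsilon} \colon M \to \bbC^{N}$ is supported in $B_{j}$
and that, as $\varepsilon \to 0$,
\begin{enumerate}
\item $R_{j, \varepsilon} \to 0$ in $C^{k_{j}}$;
\item $\Ker d (\iota + R_{j, \varepsilon})$ is a smooth CR structure converging to $T^{0, 1} M$ in $C^{\infty}$.
\end{enumerate}
Then, for suitable $\varepsilon_{j} > 0$,
the map $F = \iota + \sum_{j} R_{j, \varepsilon_{j}}$ is a generic embedding of class $C^{k_{1}}$,
each tail $\sum_{i \geq j} R_{i, \varepsilon_{i}}$ is of class $C^{k_{j}}$,
and $\Ker d F$ is a smooth CR structure.
This structure agrees with $T^{0, 1} M$ to infinite order at $p$
and can be made arbitrarily $C^{\infty}$-close to it.
\end{lemma}

\begin{proof}
Fix a smooth complement of $T^{0, 1} M$ in $T M \otimes \bbC$.
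Then $\Ker d(\iota + R_{j, \varepsilon})$ is the graph of a smooth bundle map $\phi_{j, \varepsilon}$
from $T^{0, 1} M$ to this complement, supported in $B_{j}$.
Given an integer $m$ and a small $\delta > 0$,
choose $\varepsilon_{j}$ so that
\[
\| R_{j, \varepsilon_{j}} \|_{C^{k_{j}}} + \| \phi_{j, \varepsilon_{j}} \|_{C^{j + m}} \leq 2^{- j} \delta.
\]
The assertions on $F$ and on the tails follow.
The series $\phi = \sum \phi_{j, \varepsilon_{j}}$ converges in $C^{\infty}$,
has $C^{m}$-norm at most $\delta$,
and is flat at $p$ because each term vanishes near $p$.
Its graph is $\Ker d F$.
This bundle is involutive away from $p$,
and hence everywhere by continuity.
\end{proof}

\section{Proof of Theorems~\ref{thm:local} and \ref{thm:higher-codimension}}
\label{section:local}

Denote by $\widehat{K}$ the polynomial hull of a compact set $K \subset \bbC^{N}$.
We consider the following condition on a point $p$ of a generic submanifold $M \subset \bbC^{N}$.
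\begin{itemize}
\item[(H)] For every compact neighborhood $K$ of $p$ in $M$,
the hull $\widehat{K}$ is a neighborhood of $p$ in $\bbC^{N}$.
\end{itemize}
This is a form of hypocomplexity in the sense of Treves~\cite{Tre92}.

\begin{theorem}
\label{thm:perturbation}
Let $M \subset \bbC^{N}$ be a smooth generic submanifold.
Suppose that $p \in M$ satisfies \textup{(H)}
and is an accumulation point of strictly pseudoconvex points.
For any integers $2 \leq k_{1} \leq k_{2} \leq \cdots$,
there is a $C^{k_{1}}$ embedding $F \colon M \to \bbC^{N}$ with the following properties.
\begin{enumerate}
\item $\Ker d F$ is a smooth CR structure.
It is arbitrarily $C^{\infty}$-close to $T^{0, 1} M$,
and agrees with it to infinite order at $p$.
\item For each $j$, the map $F$ is of class $C^{k_{j}}$ near $p$.
\item Every smooth function near $p$ annihilated by $\Ker d F$ is constant near $p$.
\item If $k_{j} = k$ for all $j$,
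then $d f(p) = 0$ for every $C^{k + 1}$ function $f$ near $p$ annihilated by $\Ker d F$.
\end{enumerate}
\end{theorem}

\begin{proof}
Starting from a compact neighborhood $K_{1}$ of $p$ in $M$,
choose inductively
\begin{itemize}
\item an open ball $D_{j} \subset \widehat{K}_{j}$ centered at $p$ with $M \cap D_{j} \subset K_{j}$;
\item a strictly pseudoconvex point $q_{j} \in M \cap D_{j} \setminus \{p\}$,
and a neighborhood $B_{j}$ of $q_{j}$ as in Section~\ref{section:perturbation}
whose closure lies in $M \cap D_{j} \setminus \{p\}$;
\item a compact neighborhood $K_{j + 1} \subset M \cap D_{j}$ of $p$
that is disjoint from $\overline{B}_{j}$ and has diameter less than $1 / j$.
\end{itemize}
Apply Lemma~\ref{lem:summation} to twists of order $k_{j}$ at $q_{j}$ supported in $B_{j}$;
this is allowed by Lemma~\ref{lem:smooth-structure}.
The resulting map $F$ satisfies (1) and (2),
and it fixes $p$ and all the $q_{j}$.
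The set $B_{i}$ is disjoint from $K_{j}$ if $i < j$,
and is contained in $D_{j}$ if $i \geq j$.
Hence
\begin{equation}
\label{eq:untouched}
F = \iota \qquad \text{on } K_{j} \setminus D_{j}.
\end{equation}

We next note that every holomorphic polynomial $P$ satisfies
\begin{equation}
\label{eq:maximum}
\sup_{D_{j}} |P| \leq \max_{K_{j}} |P| = \max_{K_{j} \setminus D_{j}} |P|.
\end{equation}
The inequality holds because $D_{j} \subset \widehat{K}_{j}$.
If the maximum over $K_{j}$ is attained in $D_{j}$,
then $|P|$ has a local maximum in $\bbC^{N}$ and $P$ is constant.
This proves the equality.

Let $f$ be a $C^{1}$ function near $p$ annihilated by $\Ker d F$.
Theorem~\ref{thm:approximation}, applied to $F(M)$,
gives polynomials $P_{\nu}$ such that $P_{\nu} \circ F \to f$ uniformly on a neighborhood $U$ of $p$.
Take $j$ with $K_{j} \subset U$.
By \eqref{eq:untouched} and \eqref{eq:maximum},
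the sequence $P_{\nu}$ converges uniformly on $D_{j}$ to a holomorphic function $h$.
Thus
\[
f = h \circ F \qquad \text{on } U \cap F^{- 1}(D_{j}),
\]
and this set is a neighborhood of $p$ and of each $q_{i}$ with $i \geq j$.

If $f$ is smooth,
then Proposition~\ref{prop:singularity} at $q_{j}$ shows that $h$ is constant,
which proves (3).
In the situation of (4),
the same proposition gives $d h(q_{i}) = 0$ for all $i \geq j$.
Hence $d h(p) = 0$, and so $d f(p) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Define $\varphi \colon \bbR^{n} \to \bbR^{N}$ by
\[
\varphi(y) = (y_{1}, \dots, y_{n},\ y_{1}^{3} + y_{2}^{2} + \dots + y_{n}^{2},\ y_{1}^{5}, \dots, y_{1}^{2 d + 1}),
\]
where the entries $y_{1}^{5}, \dots, y_{1}^{2 d + 1}$ are absent if $d = 1$.
The tube $M = \bbR^{N} + \ii\, \varphi(\bbR^{n})$ is generic of type $(n, d)$.
It is strictly pseudoconvex wherever $y_{1} > 0$,
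since the $(n + 1)$-st component of $\varphi$ is strictly convex there.
It suffices to check (H) at the origin;
we can then apply Theorem~\ref{thm:perturbation} with $k_{j} = j + 1$ for (1),
and with $k_{j} = k$ for (2).

For a smooth loop $y \colon S^{1} \to \bbR^{n}$ and $b \in \bbR^{N}$,
let $A_{y, b}$ be the holomorphic disc with $\Im A_{y, b} = \varphi \circ y$ on $S^{1}$
and $\Re A_{y, b}(0) = b$.
Its boundary lies in $M$, and its center is $b + \ii\, \mathcal{M}(y)$, where
\[
\mathcal{M}(y) = \frac{1}{2 \pi} \int_{0}^{2 \pi} \varphi(y(\vartheta))\, d \vartheta.
\]
Set $y^{0}(\vartheta) = (\delta \sin \vartheta, 0, \dots, 0)$.
Then $\mathcal{M}(y^{0}) = 0$.
Suppose that $\xi \in \bbR^{N}$ annihilates the image of the derivative of $\mathcal{M}$ at $y^{0}$.
This means that $\xi \cdot \del \varphi / \del y_{i}$ vanishes along $y^{0}$ for all $i$.
For $i = 1$ we obtain
\[
\xi_{1} + \sum_{j = 1}^{d} (2 j + 1)\, \xi_{n + j}\, s^{2 j} = 0
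\qquad (|s| \leq \delta),
\]
and for $i \geq 2$ we obtain $\xi_{i} = 0$.
Hence $\xi = 0$, and the derivative is surjective.
By the inverse function theorem,
the centers of the discs $A_{y, b}$,
with $y$ near $y^{0}$ in a suitable $N$-dimensional family and $b$ near $0$,
fill a neighborhood of the origin.
If $\delta$ is small,
their boundaries lie in any prescribed neighborhood $K$ of the origin in $M$.
The maximum principle puts the centers in $\widehat{K}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher-codimension}]
Let $(M_{1}, p)$ be as in Theorem~\ref{thm:local}(1), of type $(n - 1, d - 1)$.
Choose a smooth real function $\psi$ on $M_{1}$
with $\psi(p) = 0$ and a non-degenerate minimum at $p$.
On $M = M_{1} \times \bbC \times \bbR$, with points $(x, \zeta, u)$, set
\[
\omega = u + \ii\, (\psi(x) + |\zeta|^{2}).
\]
Let $T^{0, 1} M$ be spanned by
\begin{equation}
\label{eq:lifted-fields}
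\del_{\overline{\zeta}} - \ii\, \zeta\, \del_{u},
\qquad
\overline{L} - \ii\, (\overline{L} \psi)\, \del_{u}
\quad (\overline{L} \in T^{0, 1} M_{1}).
\end{equation}
This is the kernel of $d \omega$ in the involutive bundle
spanned by $T^{0, 1} M_{1}$, $\del_{\overline{\zeta}}$, and $\del_{u}$.
It is therefore a smooth CR structure of type $(n, d)$.
If $F$ is a $C^{k}$ CR embedding of a neighborhood of $p$,
then $(F, \zeta, \omega)$ is a $C^{k}$ CR embedding of a neighborhood of $o = (p, 0, 0)$.

Take a real one-form $\theta$ that annihilates $T^{1, 0} M$ and equals $d u = d \omega$ at $o$.
For a section $V$ of $T^{1, 0} M$,
the equations $\overline{V} \omega = V \overline{\omega} = 0$ give
\[
- \ii\, d \theta(V, \overline{V})
= \ii\, [V, \overline{V}]\, \omega
= 2\, \overline{V} V (\psi + |\zeta|^{2})
\qquad \text{at } o.
\]
This is positive if $V(o) \neq 0$,
so $o$ is strictly pseudoconvex.

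Let $f$ be a smooth CR function near $o$.
For small $v > 0$,
denote by $G(x, v, u)$ the mean of $f(x, \cdot\,, u)$ over the circle $|\zeta|^{2} = v$.
The mean of $\overline{\zeta}\, \del_{\overline{\zeta}} f$ is $v\, \del_{v} G$.
Thus \eqref{eq:lifted-fields} yields
\[
\del_{v} G = \ii\, \del_{u} G,
\qquad
\overline{L} G = \ii\, (\overline{L} \psi)\, \del_{u} G.
\]
Consequently, for each small $\delta > 0$,
the function $x \mapsto G(x, \delta - \psi(x), 0)$ is smooth and CR near $p$.
It is constant near $p$ by the choice of $M_{1}$.
As $d \psi(p) = 0$, we get $d_{x} G(p, \delta, 0) = 0$,
and letting $\delta \to 0$ gives $d_{x} f(o) = 0$.
Hence no smooth CR map is an immersion at $o$.
\end{proof}

\section{Embeddings of a fixed domain}
\label{section:fixed-domain}

We now prove Theorem~\ref{thm:fixed-domain}.
Here the twists are singular along annuli,
and their coefficients have poles of increasing order in the holes.
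Finitely many of these poles can be cancelled, but not all of them.

\subsection{Construction of the CR structure}

Write $(z, w)$ for the coordinates of $\bbC^{2}$ and $u = \Re w$.
For $j \geq 1$, set $r_{j} = 4^{- j}$, $u_{j} = 2 r_{j}$, and
\[
A_{j} = \{ r_{j} \leq |z| \leq 3 r_{j} \},
\qquad
I_{j} = [r_{j}, 3 r_{j}],
\qquad
E = \{0\} \cup \bigcup_{j} (A_{j} \times I_{j}).
\]
The intervals $I_{j}$ are pairwise disjoint,
and $E$ is a compact subset of $\bbC \times \bbR = \{ \Im w = 0 \}$.
Choose a smooth hypersurface $M \subset \{ \Im w \geq 0 \}$ diffeomorphic to $S^{3}$ such that
\[
M \cap \{ \Im w = 0 \} = E.
\]
To obtain it,
take a smooth convex hypersurface with a flat face in $\{ \Im w = 0 \}$ containing $E$ in its interior,
and lift it slightly near this face by a smooth non-negative function whose zero set on the face is $E$.

Let $s_{j} = (w - u_{j})^{1 / 2}$ be the branch on the closed upper half-plane that is positive for $w > u_{j}$.
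Its zero set in $M$ is the annulus $\Sigma_{j} = A_{j} \times \{u_{j}\}$,
and it is a smooth CR function on $M \setminus \Sigma_{j}$.
If $g$ is holomorphic,
then $g(z, s_{j}) = g_{0}(z, w) + s_{j} g_{1}(z, w)$ with holomorphic $g_{0}$ and $g_{1}$.
Hence
\begin{equation}
\label{eq:regularity}
(w - u_{j})^{k} g(z, s_{j}) \quad \text{is of class } C^{k} \text{ near } \Sigma_{j}
\end{equation}
for every holomorphic function $g$ near $A_{j} \times \{0\}$.

Consider the holomorphic function
\[
H_{j}(Z, s) = \varepsilon \sum_{l \geq 2 j + 3,\ l \text{ odd}} l^{- l^{2}} s^{l} Z^{1 - l^{2}}
\]
on $(\bbC \setminus \{0\}) \times \bbC$.
For small $\varepsilon > 0$,
the equation $z = Z + H_{j}(Z, s)$ has a unique solution $Z = z + G_{j}(z, s)$ close to $z$
on $\{ r_{j} / 2 < |z| < 4 r_{j},\ |s| < 1 \}$.
The function $G_{j}$ is holomorphic, divisible by $s^{2 j + 3}$,
and tends to zero uniformly with $\varepsilon$.
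Take $\chi_{j} \in C^{\infty}_{c}(B_{j})$ equal to $1$ near $\Sigma_{j}$, where
\[
B_{j} = M \cap \{ r_{j} / 2 < |z| < 4 r_{j},\ r_{j} < u < 3 r_{j},\ \Im w < r_{j} \},
\]
and set $R_{j, \varepsilon} = (\chi_{j} G_{j}(z, s_{j}), 0)$.

By \eqref{eq:regularity},
$R_{j, \varepsilon}$ is of class $C^{j + 1}$ and tends to zero in this norm.
Near $\Sigma_{j}$ and off it,
$\iota + R_{j, \varepsilon}$ is the composition of $\iota$
with the locally biholomorphic map $(z + G_{j}(z, s_{j}), w)$.
Thus $\Ker d(\iota + R_{j, \varepsilon}) = T^{0, 1} M$ there,
and also on $\Sigma_{j}$ by continuity.
Away from $\Sigma_{j}$ the map $R_{j, \varepsilon}$ is smooth and tends to zero in $C^{\infty}$.
Therefore Lemma~\ref{lem:summation} applies with $p = 0$ and $k_{j} = j + 1$.
It fixes the values of $\varepsilon$ and gives a $C^{2}$ embedding
\[
F = (Z, w) \colon M \to \bbC^{2},
\qquad
Z = z + \sum_{j} \chi_{j} G_{j}(z, s_{j}).
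\]
For the rest of this section,
$M$ carries the smooth CR structure $\Ker d F$.

\subsection{Embeddings of finite regularity}

\begin{proposition}
\label{prop:finite}
For every integer $k \geq 2$,
there is a $C^{k}$ CR embedding $M \to \bbC^{4}$.
\end{proposition}

\begin{proof}
The function $Z$ is of class $C^{k}$ outside $\Sigma = \Sigma_{1} \cup \dots \cup \Sigma_{k}$,
and is a holomorphic function of $(z, s_{j})$ near $\Sigma_{j}$.
For $j \leq k$ and an integer $m \geq 4 k^{2}$, expand
\[
(Z + H_{j}(Z, s))^{m} = \sum_{l \geq 0} Q_{j, m, l}(Z)\, s^{l}.
\]
Each $Q_{j, m, l}$ is a linear combination of the powers $Z^{m - l_{1}^{2} - \dots - l_{r}^{2}}$
with $l_{1} + \dots + l_{r} = l$.
It is thus a polynomial for $l < 2 k$, and
\[
f_{j, m} = \sum_{l < 2 k} Q_{j, m, l}(Z)\, s_{j}^{l}
\]
is defined on all of $M$.
Near $\Sigma_{j}$ we have $Z + H_{j}(Z, s_{j}) = z$,
so $f_{j, m} - z^{m}$ has the form \eqref{eq:regularity}.

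Put $P(w) = \prod_{j \leq k} (w - u_{j})^{k}$ and $P_{j}(w) = P(w) / (w - u_{j})^{k}$, and define
\[
f_{m} = \sum_{j \leq k} P_{j}(w) f_{j, m},
\qquad
\Phi = (w,\ P(w) Z,\ f_{m},\ f_{m + 1}).
\]
Outside $\Sigma$,
the components of $\Phi$ are locally holomorphic functions of $(Z, w)$,
and so they are CR functions of class $C^{k}$.
Near $\Sigma_{j}$ with $j \leq k$,
the functions
\[
P(w) Z,
\qquad
f_{m} - P_{j}(w) z^{m},
\qquad
f_{m + 1} - P_{j}(w) z^{m + 1}
\]
have the form \eqref{eq:regularity}.
Hence $\Phi$ is of class $C^{k}$ on $M$,
and its components are CR by continuity.

The zero set of $P(w)$ in $M$ is exactly $\Sigma$.
Outside it,
the first two components of $\Phi$ determine $F$ and $d F$.
On $\Sigma_{j}$ we have
\[
\Phi = (u_{j},\ 0,\ P_{j}(u_{j}) z^{m},\ P_{j}(u_{j}) z^{m + 1}),
\qquad
d f_{m} \wedge d w = m P_{j}(u_{j}) z^{m - 1} d z \wedge d w,
\]
where $P_{j}(u_{j}) \neq 0$ and $z \neq 0$.
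It follows that $\Phi$ is an injective CR immersion,
which is an embedding since $M$ is compact.
\end{proof}

\subsection{Smooth CR functions}

\begin{proposition}
\label{prop:no-smooth}
Every smooth CR function $f$ near $0 \in M$ satisfies $d f \wedge d w = 0$ at $0$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:approximation},
$f$ is a uniform limit of polynomials in $(Z, w)$ on a neighborhood of $0$.
Fix $j$ so large that this neighborhood contains $A_{j} \times I_{j}$.
On $A_{j} \times I_{j}$ near $\Sigma_{j}$,
the CR structure is spanned by $\del_{\overline{z}}$.
Thus $f(z, u)$ is holomorphic in $z$ there,
and so are the coefficients of its Taylor series $\sum_{i} a_{i}(z) (u - u_{j})^{i}$.

Let $A' = \{ 3 r_{j} / 2 < |Z| < 5 r_{j} / 2 \}$.
For $Z \in A'$ and small $s \geq 0$, set
\[
h(Z, s) = f(Z + H_{j}(Z, s),\ u_{j} + s^{2}) = (f \circ F^{- 1})(Z,\ u_{j} + s^{2}).
\]
The first expression shows that $h$ is smooth, and holomorphic in $Z$.
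The second shows that $h(\cdot\,, s)$ is a uniform limit of polynomials,
so its Laurent series has no negative powers.
The same then holds for the Taylor coefficients $b_{l}(Z)$ of $h$ at $s = 0$.
Write $H_{j} = \sum_{l \geq 1} c_{l} s^{l} Z^{1 - l^{2}}$. We have
\begin{equation}
\label{eq:coefficients}
b_{l}(Z) = \sum_{2 i + l_{1} + \dots + l_{r} = l}
\frac{c_{l_{1}} \cdots c_{l_{r}}}{r!}\,
a_{i}^{(r)}(Z)\, Z^{r - l_{1}^{2} - \dots - l_{r}^{2}},
\end{equation}
where $i, r \geq 0$ and $l_{1}, \dots, l_{r} \geq 1$.

We claim that the Laurent series of $a_{i}$ on $A'$ has no power below $- (2 i)^{2}$.
If this holds for an index $i$,
then the corresponding term of \eqref{eq:coefficients} has no power below
\begin{equation}
\label{eq:pole-order}
- \bigl( (2 i)^{2} + l_{1}^{2} + \dots + l_{r}^{2} \bigr) \geq - l^{2}.
\end{equation}
For even $l$,
the right-hand side of \eqref{eq:coefficients} is $a_{l / 2}$ plus terms with $i < l / 2$.
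The claim follows by induction, starting from $a_{0} = b_{0}$.

Now let $l \geq 2 j + 3$ be odd, so that $c_{l} \neq 0$.
One term of \eqref{eq:coefficients} is $c_{l} Z^{1 - l^{2}} a_{0}'(Z)$.
In every other term,
at least two of the numbers $2 i, l_{1}, \dots, l_{r}$ are positive,
so the sum of squares in \eqref{eq:pole-order} is at most $(l - 1)^{2} + 1$.
Therefore $a_{0}'$ has no power below
\[
(l^{2} - 1) - \bigl( (l - 1)^{2} + 1 \bigr) = 2 l - 3.
\]
Since $l$ is arbitrarily large, $a_{0}' = 0$.
This means that $d f \wedge d w = 0$ on $\Sigma_{j}$.
The annuli $\Sigma_{j}$ converge to $0$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed-domain}]
Proposition~\ref{prop:finite} provides the embeddings.
By Proposition~\ref{prop:no-smooth},
the differentials at $0$ of smooth CR functions are multiples of $d w(0) \neq 0$.
The differentials of the components of a CR immersion span a space of dimension two,
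so there is no smooth CR immersion near $0$.
\end{proof}

\section{Szeg\H{o} projection near the Rossi sphere}
\label{section:Rossi}

In this section the holomorphic extension is forced by a global mechanism:
the evenness of CR functions on the Rossi sphere.

\subsection{The Rossi sphere and its ambient surface}

On the unit sphere $S^{3} \subset \bbC^{2}$, set $L = \overline{w}\, \del_{z} - \overline{z}\, \del_{w}$.
For $0 < t < 1$,
the \emph{Rossi sphere}~\cite{Ros65} is $S^{3}$ with the CR structure $T^{0, 1} = \bbC (\overline{L} + t L)$.
It converges to the standard sphere as $t \to 0$.

We recall Rossi's realization of these structures.
On $Y = \{ \zeta = (z, w) \in \bbC^{2} \mid |\zeta| > 1 \}$, define
\[
X(\zeta) = \biggl( z^{2} + \frac{\overline{w}^{2}}{|\zeta|^{4}},\ 
z w - \frac{\overline{z}\, \overline{w}}{|\zeta|^{4}},\ 
w^{2} + \frac{\overline{z}^{2}}{|\zeta|^{4}} \biggr).
\]
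Direct computation gives
\begin{equation}
\label{eq:quadric}
X_{1} X_{3} - X_{2}^{2} = 1,
\qquad
|X_{1}|^{2} + 2 |X_{2}|^{2} + |X_{3}|^{2} = |\zeta|^{4} + |\zeta|^{- 4}.
\end{equation}
The map $X$ is $SU(2)$-equivariant,
and at the point $(r, 0)$ we have $d X_{1} = 2 r\, d z$ and $d X_{2} = r\, d w - r^{- 3} d \overline{w}$.
Thus $X$ is a local diffeomorphism from $Y$ to the quadric in \eqref{eq:quadric}.
We give $Y$ the complex structure that makes $X$ holomorphic.
Since $X$ is even, $\zeta \mapsto - \zeta$ is an automorphism of $Y$.

By \eqref{eq:quadric},
each sphere $S_{r} = \{ |\zeta| = r \}$ is strictly pseudoconvex in $Y$,
with $\{ |\zeta| < r \}$ as its pseudoconvex side.
The vector field $\overline{L} + r^{- 4} L$ annihilates $\omega \mapsto X(r \omega)$ on $S^{3}$.
Hence $S_{r}$ is the Rossi sphere with $t = r^{- 4}$.

\subsection{Spherical harmonics}

Let $\mathcal{H}_{a, b}$ be the space of spherical harmonics of bidegree $(a, b)$.
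These spaces decompose $L^{2}(S^{3})$ orthogonally.
The fields $L$ and $\overline{L}$ map $\mathcal{H}_{a, b}$
to $\mathcal{H}_{a - 1, b + 1}$ and $\mathcal{H}_{a + 1, b - 1}$ respectively, and
\[
- \overline{L} L = a (b + 1),
\qquad
- L \overline{L} = (a + 1) b
\qquad \text{on } \mathcal{H}_{a, b};
\]
see \cite[Section 5.2]{Tak24}.
In particular,
$L$ is injective on $\mathcal{H}_{a, b}$ if $a > 0$,
and $\overline{L}$ is injective if $b > 0$.

\begin{lemma}[Burns~\cite{Bur79}]
\label{lem:even}
Every smooth CR function on the Rossi sphere is even.
\end{lemma}

\begin{proof}
Let $f$ be such a function and $m$ an odd integer.
Denote by $f_{b}$ the component of $f$ in $\mathcal{H}_{m - b, b}$,
and put $f_{- 1} = f_{m + 1} = 0$.
Then $\overline{L} f_{b + 1} + t L f_{b - 1} = 0$ for $0 \leq b \leq m$.
Taking $b = 0, 2, \dots, m - 1$ gives $f_{1} = f_{3} = \dots = f_{m} = 0$,
and taking $b = m, m - 2, \dots, 1$ gives $f_{m - 1} = \dots = f_{0} = 0$.
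\end{proof}

\subsection{Irregularity of the Szeg\H{o} projection}

\begin{proof}[Proof of Theorem~\ref{thm:Szego}]
We may assume that $k \geq 4$.
Fix $r > 1$.
For small $\delta > 0$, consider the strictly pseudoconvex hypersurface
\[
M = \{ (r + \delta \Re \omega_{1})\, \omega \mid \omega = (\omega_{1}, \omega_{2}) \in S^{3} \} \subset Y
\]
and the point $q = (- (r - \delta), 0) \in M$.
Let $F = F_{\varepsilon} \colon M \to Y$ be a twist of order $k$ at $q$,
supported near $q$ in a holomorphic chart of $Y$.
By Lemma~\ref{lem:smooth-structure},
$\Ker d F$ is a smooth CR structure on $M \cong S^{3}$.
Choosing $r$ large, then $\delta$ small, and then $\varepsilon$ small,
we can make it as close to the standard structure as we wish;
in particular it is strictly pseudoconvex.
The map $X \circ F$ is a $C^{k}$ CR immersion into $\bbC^{3}$.

The image $M' = F(M)$ is the radial graph of $r + \sigma$,
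where $\sigma \in C^{k}(S^{3})$ is $C^{2}$-small and $\sigma > - 2 \delta$.
The radial graphs of
\[
r + (1 - \lambda) \sigma - 2 \lambda \delta,
\qquad 0 \leq \lambda \leq 1,
\]
are therefore strictly pseudoconvex.
They foliate the closure of the open shell $\Omega$ between $M'$ and $S_{r - 2 \delta}$.
The antipode $- q = (r - \delta, 0)$ belongs to $\Omega$,
since $M'$ has radius $r + \delta$ in its direction.

Let $f$ be a smooth function on $M$ annihilated by $\Ker d F$.
Then $f \circ F^{- 1}$ is a $C^{k}$ CR function on $M'$.
The first part of Theorem~\ref{thm:extension} extends it holomorphically to an inner collar of $M'$.
If the extension is defined on the union of the leaves with $0 < \lambda < \lambda_{0}$,
the second part continues it across the compact leaf $\lambda = \lambda_{0}$.
We thus obtain a holomorphic extension $\widetilde{f}$ to a neighborhood of $\Omega \cup S_{r - 2 \delta}$,
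continuous up to $M'$.

By Lemma~\ref{lem:even},
$\widetilde{f}$ is even on $S_{r - 2 \delta}$.
The set $\Omega \cap (- \Omega)$ is again a connected shell with inner boundary $S_{r - 2 \delta}$,
so the identity theorem gives
\[
\widetilde{f}(\zeta) = \widetilde{f}(- \zeta) \qquad \text{on } \Omega \cap (- \Omega).
\]
The function $h(\zeta) = \widetilde{f}(- \zeta)$ is holomorphic on a full neighborhood of $q$,
and it agrees with $\widetilde{f}$ on $\Omega$ near $q$.
Hence $f = h \circ F$ near $q$.
Proposition~\ref{prop:singularity} implies that $h$ is constant near $q$.
It follows that $\widetilde{f}$, and hence $f$, is constant.

Finally,
the polynomials in $X \circ F$ form an infinite dimensional space of $L^{2}$ CR functions,
so $\Pi$ has infinite rank.
Since $\Pi(C^{\infty}(M))$ is dense in the range of $\Pi$,
it contains a non-constant CR function.
This function is not smooth by what we have just proved.
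\end{proof}

\section{Concluding remarks}
\label{section:remarks}

The local examples of hypersurface type in Theorems~\ref{thm:local} and \ref{thm:fixed-domain}
are not pseudoconvex.
Both constructions depend on holomorphic discs that cross the hypersurface or fill holes in it,
and Theorem~\ref{thm:higher-codimension} needs codimension at least two.
Our results therefore do not cover the following case.

\begin{problem}
Let $M$ be a smooth pseudoconvex CR manifold of hypersurface type
with local CR embeddings of every finite regularity.
Does $M$ have smooth local CR embeddings?
\end{problem}

The immersion in Theorem~\ref{thm:Szego} is not injective:
it identifies antipodal points along $\Re \omega_{1} = 0$.
This is tied to the proof,
in which one sheet of the image passes inside the other.
It would be interesting to know how much regularity is needed
once such identifications are excluded.

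\begin{problem}
Suppose that the continuous CR functions, in the sense of distributions,
separate the points of a closed strictly pseudoconvex CR three-manifold.
Is this manifold smoothly embeddable?
\end{problem}

\end{document}
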